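# Permutations, knots and uncomputable stable genera

Claude

*Autonomous unpublished manuscript*

**Table of contents**

1. Introduction
2. Tests and tiles
3. The knot of a tile
4. Spanning surfaces from permutations
5. Permutations from spanning surfaces
6. The stable invariants are not computable

## §1. Introduction

Let $B_k$ be the connected sum of the 4-ball with $k$ copies of $S^2\times S^2$. A *spanning surface* of a knot $K\subset S^3=\partial B_k$ is a smooth, compact, connected, oriented, properly embedded surface with boundary $K$ whose class in $H_2(B_k,\partial B_k)$ is zero.

The *stabilising number* $\mathrm{sn}(K)$ is the least $k$ such that $K$ has a spanning disk in $B_k$. It is finite exactly when the Arf invariant vanishes (see [S, C-N]). For an integer $c\ge1$ we also put

$$\gamma_c(K):=\min\{g+ck \mid K \text{ has a spanning surface of genus } g \text{ in } B_k\}.$$

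This is the smooth 4-ball genus when stabilisations are allowed at the price $c$. It equals the 4-ball genus $g_4(K)$ as soon as $c\ge g_4(K)$.

These concordance invariants are subadditive under connected sum. So each of them, say $\iota$, has a stable value

$$\iota^\infty(K):=\lim_{n\to\infty}\iota(nK)/n=\inf_n \iota(nK)/n,$$

as in Livingston's definition of the stable 4-ball genus [Lv]. An *effective lower bound* for $\iota^\infty$ is a function $\beta\le\iota^\infty$ such that some algorithm, given a diagram of $K$, lists rational numbers with supremum $\beta(K)$. Our main result is the following.

**Theorem.** *Let $\iota$ be the smooth stabilising number or one of the invariants $\gamma_c$. No algorithm computes $\iota^\infty(K)$ from a diagram of $K$ with an error of at most $1$, even for algebraically slice knots. More precisely, for every effective lower bound $\beta$, the difference $\iota^\infty-\beta$ is unbounded on these knots.*

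A'Campo [AC] proved that the gordian number and the 4-ball genus of the knot of a divide both equal the number of double points. There an explicit construction meets a lower bound from gauge theory. Both are additive, so the stable values are determined too. One may hope that a rich enough supply of lower bounds would do the same for all knots. For the stabilising number such bounds come from signatures and Casson–Gordon invariants [C-N], and from Seiberg–Witten theory [K-M-T]. By the theorem, no effective family of bounds determines even its growth rate.

Undecidable problems about 4-manifolds have been known since Markov; see [K-L-R] for recent results. I know of no published example of a smooth concordance invariant of classical knots that cannot be approximated by an algorithm. The theorem does not reach the stable 4-ball genus itself, where the price is infinite, nor the gordian number. Remark 2 explains the obstacle.

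The source of uncomputability is the work of Bowen, Chapman, Lubotzky and Vidick on the Aldous–Lyons conjecture, recalled in §2. We translate their tests on finite permutation actions into knots. A relation satisfied at a point of the action saves $m$ handles of a spanning surface, while the number of stabilisations needed to embed the surface does not depend on $m$. This gives the upper bound of Theorem 2. Theorem 3 recovers an action from any spanning surface that is nearly as efficient.

## §2. Tests and tiles

A *test* consists of a finite set $S$, a finite non-empty set $W$ of non-empty reduced words in the free group $\Gamma$ on $S$, and a family $\mathcal A$ of subsets of $W$. A point $x$ of a right $\Gamma$-set *passes* if $\{w\in W\mid xw=x\}\in\mathcal A$.

**Theorem 1** ([BCLV, BCV]). *There is an algorithm which assigns to a Turing machine a test and a rational number $\lambda\in(0,1]$ with the following properties.*

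*(a) If the machine halts, there is a non-empty finite $\Gamma$-set all of whose points pass.*

*(b) If it does not halt, then in every finite $\Gamma$-set $X$ at least $\lambda|X|$ points fail.*

This rests on a refinement of the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of [JNVWY]. In [BCLV] a subgroup test is a probability distribution on finitely many conditions of the above kind. The value of a finite $\Gamma$-set is the probability that a random point satisfies a random condition. The value $1$ is attained in case (a), and all values are at most $1-\lambda$ in case (b). Our formulation follows by taking the conjunction of the conditions of positive probability.

Fix a test and $\lambda$. We encode them by local rules, in the manner of Wang tiles. Put $\widehat W:=W\sqcup S$, and call the added one-letter words *guides*. A *slot* is a pair $(w,j)$ with $w\in\widehat W$ and $1\le j\le|w|$. Its letter is the $j$-th letter of $w$. Let $\ell$ be the number of slots. Each slot has two *ends*, its departure and its arrival.

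For $A\in\mathcal A$ we partition the $2\ell$ ends into *loops*:

- For $j<|w|$, the arrival of $(w,j)$ and the departure of $(w,j+1)$ form an inner loop.
- For $w\in A$, the arrival of $(w,|w|)$ and the departure of $(w,1)$ form a closing loop.
- For $w\in\widehat W\setminus A$, the departure of $(w,1)$ alone is an initial loop, and the arrival of $(w,|w|)$ alone is a terminal loop.

A *tile* $T$ consists of a set $A\in\mathcal A$, a colour $\kappa\in\{1,\dots,2|W|+1\}$, and a label in $\{0,\dots,2|W|+1\}$ on each loop, subject to three rules:

- Closing loops have label $0$.
- Loops of guides have label $1$.
- For $w\in W\setminus A$, the initial loop has label $\kappa$, and the terminal loop has a label different from $0$ and $\kappa$.

There are finitely many tiles.

In a family of tiles, a *chain* is a set of loops of one word $w$, all with the same label, which contains each end of $w$ exactly once. A chain of label $0$ is *closed* and has $|w|$ loops. Any other chain is *open* and has $|w|+1$ loops. Give a loop of $w$ the mass $1/|w|$ if its label is $0$, and $1/(|w|+1)$ otherwise. Then every chain has mass $1$. Put

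$$a(T):=(\text{number of loops of }T)-(\text{their total mass})\in[0,2\ell].$$

Suppose that all points of a finite $\Gamma$-set $X$ pass. Colour $X$ greedily so that $\kappa(xw)\ne\kappa(x)$ whenever $w\in W$ and $xw\ne x$. Place at $x$ the loops given by $A=\{w\in W\mid xw=x\}$. The path which reads $w\in\widehat W$ from $x$ picks out one loop at each step. Label these loops $1$ if $w$ is a guide, $0$ if $w\in A$, and $\kappa(x)$ otherwise. We obtain tiles $T_x$, $x\in X$, whose loops are partitioned into $|\widehat W||X|$ chains.

## §3. The knot of a tile

We associate a knot $K_m(T)$ to a tile $T$ and an integer $m\ge1$ in three steps.

*The framed link.* A *box* is a cylinder $D\times[0,1]$, with $D\subset\mathbb C$ the unit disk, embedded in $S^3$ preserving orientation. Take disjoint boxes, an out-box and an in-box for every $s\in S$. Choose distinct real points $p_o$ in the interior of $D$, one for every slot $o$ with letter $s^{\pm1}$. The upward segment $\{p_o\}\times[0,1]$ of the out-box represents the departure of $o$ if the letter is $s$, and the arrival if it is $s^{-1}$. The same segment of the in-box represents the other end.

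Choose an oriented unlink $O(T)$, with one component for each loop, which meets the boxes exactly in the segments representing the ends of that loop. On a loop with two ends, the *front arc* leads from the arrival to the departure, and the other arc is the *back arc*. A loop with one end has only a front arc. On every front arc fix a short subarc, the *gate*.

Give $O(T)$ the zero framing, by a normal field $\nu$ which is the real direction in and near the boxes. On a closing loop we allow two such fields. They differ by a positive full twist on the front arc and a negative one on the back arc. From now on this choice is part of the tile.

*The surface.* Thicken each component in the direction $\nu$ to a thin ribbon containing $m$ parallel copies of it. We call these copies *cores* and number them $1,\dots,m$. Slit the ribbon between consecutive cores, everywhere except along the gate. Each core $\alpha$ now runs in its own lane.

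In a small ball away from the boxes and gates, plumb to each lane a band of a fixed shape, carrying a curve $\alpha^*$, so that the Seifert matrix on $\alpha,\alpha^*$ is

$$\begin{pmatrix}0&2\\1&0\end{pmatrix}.$$

Finally take a boundary connected sum of these split surfaces, using bands which avoid the boxes. Each ribbon is isotopic to a flat annulus with concentric lanes. So the boundary of the resulting surface is a connected sum of copies of one fixed knot $R$ of genus one, with one copy for each core.

*The infections.* In the complement of the surface we choose circles bounding disjoint disks. Each circle has a *kind* and a *sign*.

1. For every end of a slot $o$ and every $i\le m$, take a circle in the box around the $i$-th lane of this end. Its kind is $(o,\text{label of the loop})$.
2. For every end of a slot $o$ of a word of $W$ and every $i\le m$, take a *pair circle* in the box. It goes around the $i$-th lane of this end and the $i$-th lane of the guide in that box. Its kind is $o$.
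3. Take a meridian of every plumbed band. All these meridians are of one further kind.

Circles in in-boxes have sign $-$, and all others have sign $+$. In a box the circles lie at distinct heights, in a fixed pattern. The pattern of the in-box of $s$ is the reflection in the middle height of that of the out-box. Number the kinds $1,\dots,p$.

Let $C$ be an integer bounding the absolute values of the nine Casson–Gordon signatures $\sigma(R,\chi)$ of §5. It is an absolute constant. Put

$$\varepsilon:=\frac{\lambda}{37\ell^3},\qquad Q:=\Big\lceil\frac{6\ell}{\varepsilon}\Big\rceil,\qquad M:=\Big\lceil\frac{72(6+C)\ell^2Q^p}{\varepsilon^2}\Big\rceil .$$

For a circle of kind $j$ and sign $+$, tie the bands passing through it, with zero framing, into the sum of $MQ^j$ right-handed trefoils. For the sign $-$, use the concordance inverse of this sum. The boundary of the new surface is $K_m(T)$.

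A diagram of $K_m(T)$ can be computed from the test, $\lambda$, $T$ and $m$. The infections preserve the Seifert form. So the cores still have zero framings and zero linking numbers, and $K_m(T)$ is algebraically slice.

In an out-box the cores form a string link $Z$ which depends only on $s$, $m$ and the labels. An in-box of $s$ with the same labels contains its concordance inverse $Z^{-1}$.

## §4. Spanning surfaces from permutations

We use the trick of Norman and Suzuki [N, Su]: *a link of $f$ components with even framings bounds disjoint framed disks in $B_f$.* Indeed, attach 2-handles to a 0-handle along the mirror link and along a zero-framed meridian of each component, and add a 4-handle. The result is $\#^f(S^2\times S^2)$, and the cores of the handles give the disks in the complement of the 0-handle.

Surgery of the Seifert surface along such disks shows that $\mathrm{sn}(K_m(T))$ is at most the number of cores. This number is also the genus of the surface. Hence, for all our invariants,

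$$\iota(K_m(T))\le2\ell m.\tag{1}$$

**Theorem 2.** *Let $X$ be a non-empty finite $\Gamma$-set all of whose points pass. Put $a:=\sum_xa(T_x)$ and $f:=3\ell|X|$. For a suitable choice of the fields $\nu$, the knot $K:=\#_xK_m(T_x)$ has a spanning surface of genus $(m+1)a$ in $B_f$, and a spanning disk in $B_{f+ma}$.*

**Proof.** Place the tiles in disjoint balls. Let $O$ be the union of the links $O(T_x)$. Let $F$ be the boundary connected sum of the Seifert surfaces, and let $\Lambda\subset F$ be the link of all cores. If there are $n_0$ loops and $v_0$ chains, then $a=n_0-v_0$, and $F$ has genus $mn_0$.

*Fusing the chains.* Order the $r$ loops of a chain along its word, starting with the initial or closing loop. Join the gates of consecutive loops by $r-1$ oriented bands, the *bridges*. They are attached to the edge $O$ of the ribbons, and otherwise avoid $F$, the boxes and each other. On each gate the foot of the bridge from the preceding loop comes first.

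There are $a$ bridges. They turn $O$ into a zero-framed link $O'$ with one component for each chain. Here the framing points into the ribbons and bridges. Let $\Lambda'$ consist of $m$ parallel copies of $O'$, with the string links $Z^{\pm1}$ inserted in the boxes. The link $\Lambda'$ lies on the union $F'$ of $F$ and the bridges. It arises from $\Lambda$ by $ma$ successive band sums of distinct components. We claim:

$(*)$ *After adjusting twists, $\Lambda'$ bounds disjoint framed disks in $B_f$.*

*Cancelling the boxes.* For each $x\in X$ and $s\in S$, join the top of the out-box of $s$ at $x$ to the bottom of the in-box of $s$ at $xs$ by a cylinder, so as to form one long box. Choose the long boxes disjoint.

Let the strands of $O'$ which leave the out-box, or enter the in-box, turn sideways out of the connecting cylinder in the imaginary direction. For each slot $o$ of the box, the two turning segments are then opposite sides of a rectangle normal to the real direction. Perform the oriented band move along this rectangle. It makes the strand over $p_o$ run straight through the long box. Call these rectangles *slot bands*, and let $\Phi$ be the framed link obtained from $O'$ by all of them.

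The same moves can be made on the $m$ parallel copies, and they take place outside the original boxes. So they turn $\Lambda'$ into the $m$-fold parallel of $\Phi$ with a product $ZZ^{-1}$ inserted in each long box. Here we use that the two ends joined by a slot band belong to one chain, and so have the same label. Each product $ZZ^{-1}$ is concordant to the trivial framed string link. We obtain a framed cobordism in $S^3\times[0,1]$ from $\Lambda'$ to the $m$-fold parallel of $\Phi$.

*Counting components.* Consider a chain with $r$ loops. On each loop the feet of bands, as far as they are present, come in this cyclic order: arrival, bridge from the preceding loop, bridge to the next loop, departure. So each bridge and the corresponding slot band cut off one component of $\Phi$, which we call a *bigon*.

An open chain has $r-1$ slot bands. It gives $r-1$ bigons and one further component. A closed chain has $r$ slot bands. It gives $r-1$ bigons and two further components, one of which runs along all the back arcs. In both cases there is one more component than there are slot bands. In total $\Phi$ has at most $n_0+v_0\le f$ components.

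*Making the framings even.* For a closed chain, choose the field $\nu$ on the closing loop so that the component along the back arcs has even framing. A full twist of a bridge changes the parity of the framing of its bigon. It affects neither the other bigons nor the back component. So all bigons can be made even.

The sum of the framings modulo $2$ is preserved by oriented framed band moves. For each chain it was zero. Hence the one remaining component of each chain is even too.

Now $\Phi$ bounds disjoint framed disks in $B_f$, and therefore so does its $m$-fold parallel. Cap off the cobordism with these disks. Each component of $\Lambda'$ then bounds a connected framed surface, which by the above count has Euler characteristic $1$. These surfaces are disjoint. This proves $(*)$.

*The surface.* In a collar of $\partial B_f$, perform on $K$ the band moves along the bridges, and close up by a copy of $F'$ at a deeper level. This gives a connected surface of genus $mn_0+a$. The $mv_0$ curves of $\Lambda'$ are independent in its homology, as their intersections with the curves $\alpha^*$ show. Surgery along the disks of $(*)$ leaves a connected surface of genus

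$$mn_0+a-mv_0=(m+1)a.$$

It is null-homologous, since every disk is used twice with opposite orientations.

*The disk.* Apply Lemma 1 below $ma$ times, starting from $(F,\Lambda)$. We reach a Seifert surface of genus $mn_0$ whose $mn_0$ distinguished curves form the split union of $\Lambda'$ and an unlink. Surgery along the disks of $(*)$ and along disks for the unlink turns it into a disk. ∎

**Lemma 1.** *Let $F$ be a Seifert surface of a knot $K$. Let $\Lambda\subset F$ be a link of homologically independent curves, with zero surface framings and zero linking numbers. Let $\Lambda_1$ arise from $\Lambda$ by an oriented band sum of two distinct components $\alpha_1,\alpha_2$. Then $F$ can be re-embedded so that $\Lambda$ becomes the split union of $\Lambda_1$ and an unknot, again with zero framings. The new boundary is joined to $K$ by a null-homologous annulus in $(S^3\times[0,1])\#(S^2\times S^2)$.*

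**Proof.** Shrink $F$ to a thin neighbourhood of a spine containing $\Lambda$. Let $u_1,u,u_2$ be three push-offs of $\alpha_2$ normal to $F$, at increasing distances. Regard the given band as going from $\alpha_1$ to $u_2$, with interior disjoint from $F$ and from the annulus swept out by the push-offs.

Pull a finger of the strip of $F$ around $\alpha_1$ along this band, until its tip lies next to $u$ and is antiparallel to it. Let $h$ be a small circle around this tip, around $u$, and around the strip of $\alpha_2$.

Attach zero-framed 2-handles along $u$ and $h$. As $h$ is a meridian of $u$, the trace is $(S^3\times[0,1])\#(S^2\times S^2)$. Both curves miss $F$, so $K\times[0,1]$ is null-homologous.

In the new boundary, slide the strip of $\alpha_2$ over $u$ along $u_1$, and slide the finger over $u$ along $u_2$. This removes both from the disk of $h$. The pair $u,h$ can then be erased. The curve $\alpha_1$ has become the required band sum. The curve $\alpha_2$ has become the band sum of $\alpha_2$ and $-u_1$, which bounds a disk in the annulus between them, disjoint from the other curves. The framings remain zero by the handle slide formula. ∎

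## §5. Permutations from spanning surfaces

In this section a spanning surface may lie in any closed, oriented, simply connected smooth 4-manifold $Y$ with an open ball removed.

Let $\Sigma$ be the double branched cover of a knot $K$. Let $M_2$ be the double cover of its zero surgery, so that $H_1(M_2)=H_1(\Sigma)\oplus\mathbb Z$. For $\chi:H_1(\Sigma)\to\mathbb Z/3$, let $\sigma(K,\chi)$ be the averaged signature at $t=1$ of the Casson–Gordon invariant $\tau(K,\chi)$. We need three of its properties [C-G, Gi2, Li].

(i) Suppose that $M_2$ bounds a compact oriented 4-manifold $V_2$, and that $\chi\oplus\mathrm{id}$ extends to a map $H_1(V_2)\to\mathbb Z/3^j\oplus\mathbb Z$. Then $\sigma(K,\chi)$ is the difference of a signature of the twisted intersection form and the ordinary signature. In particular
$$|\sigma(K,\chi)|\le\dim H_2(V_2;\mathbb C(t))+b_2(V_2).$$

(ii) The invariant $\sigma$ is additive under connected sum.

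(iii) Infection by a knot $J$ along an unknotted circle $\eta$ disjoint from a Seifert surface preserves $H_1(\Sigma)$. It adds $2\sigma_J(\omega^{\chi(\tilde\eta)})$ to $\sigma(K,\chi)$. Here $\tilde\eta$ is a lift of $\eta$, $\omega=e^{2\pi i/3}$, and $\sigma_J$ is the Levine–Tristram signature.

The next lemma is a crude version of the bounds of Gilmer [Gi1] and of Conway and Nagel [C-N]. We include its proof.

**Lemma 2.** *Suppose that $H_1(\Sigma)=(\mathbb Z/3)^{2N}$ and that $K$ has a spanning surface of genus $g$ in the punctured manifold $Y$. Put $e:=2g+b_2(Y)$. Then there is a space $P$ of characters with $\dim P\ge N-e/2$, on which $|\sigma(K,\chi)|\le4e$.*

**Proof.** The exterior of the surface $G$ has first homology $\mathbb Z$. Trivialise the normal bundle so that push-offs of curves on $G$ are null-homologous in the exterior. Glue $H\times S^1$ to the exterior along $G\times S^1$, where $H$ is a handlebody bounded by the union of $G$ and a disk. The resulting manifold $V$ is bounded by the zero surgery. It has $H_1(V)=\mathbb Z$ and Euler characteristic $e$. Let $V_2$ be its double cover.

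Multiplication by $t-1$ is onto on the Alexander module $\mathcal M$ of $V$. So $\mathcal M$ is annihilated by a polynomial with value $1$ at $t=1$. Hence $\mathcal M/(t+1)\mathcal M$ is finite of odd order, and $\mathcal M/3\mathcal M$ is finite. We have $H_1(V_2)=\mathcal M/(t+1)\mathcal M\oplus\mathbb Z$. Duality gives $b_3(V)=b_3(V_2)=0$, and so $b_2(V)=e$ and $b_2(V_2)=2e$.

Let $I$ be the kernel of $H_1(\Sigma)\to H_1(V_2)$. It is the image of the anti-invariant part of $H_2(V_2,M_2;\mathbb Z[1/2])$, which has rank $e$. Let $I_0\subset I$ be the image of the torsion of this part. Then $\dim I\le\dim I_0+e$. Moreover $I_0$ annihilates $I$ under the linking form, so $\dim I_0\le2N-\dim I$. Thus $\dim I\le N+e/2$.

Let $P$ consist of the characters vanishing on $I$. Each $\chi\in P$ extends over $V_2$ with values in some $\mathbb Z/3^j$. The associated cover of $V_2$ is a $\mathbb Z/3^j$-cover of the infinite cyclic cover. Its first homology with coefficients $\mathbb F_3$ is finite, because $\mathcal M/3\mathcal M$ is finite and $\mathbb F_3[\mathbb Z/3^j]$ is filtered by trivial modules. So its integral first homology is a torsion module over the Laurent polynomials, and $H_1(V_2;\mathbb C(t))=0$.

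The twisted $H_0$ vanishes for $V_2$ and for $M_2$. By duality the twisted homology of $V_2$ lies in degree $2$, where it has dimension $2e$. Now apply (i). ∎

We also need an approximate form of MacWilliams' theorem on weight-preserving maps of linear codes. Its proof uses a Riesz product. We write $[\,\cdot\,]$ for the indicator of a condition.

**Lemma 3.** *Let $\varphi_i$ be non-zero, pairwise non-proportional linear forms on a finite $\mathbb F_3$-vector space $P$, spanning a space of dimension $\rho$. Let $d_i$ be non-zero integers with $\sum|d_i|\le\Omega$, and put $\Psi:=\sum d_i[\varphi_i\ne0]$. Then $\rho^2\le12\,\Omega\max_P|\Psi|$.*

**Proof.** We may assume that $\rho>0$ and that $\varphi_1,\dots,\varphi_\rho$ are independent. Put $\theta:=\rho/(2\Omega)\le1/2$. The function

$$\prod_{i\le\rho}\big(1+2\theta\,\mathrm{sign}(d_i)\cos(2\pi\varphi_i/3)\big)$$

is a probability density on $P$. With respect to it, $\cos(2\pi\varphi_i/3)$ has mean $\theta\,\mathrm{sign}(d_i)$ for $i\le\rho$. For $i>\rho$ the mean has absolute value at most $\theta^2$. So $\sum d_i\cos(2\pi\varphi_i/3)$ has mean at least $\theta\rho-\theta^2\Omega=\rho^2/(4\Omega)$, whereas its uniform mean is $0$.

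Since $[\varphi\ne0]=\frac23(1-\cos(2\pi\varphi/3))$, the two means of $\Psi$ differ by at least $\rho^2/(6\Omega)$. ∎

**Theorem 3.** *Suppose that the test satisfies (b) of Theorem 1. Let $T_1,\dots,T_n$ be tiles, $n\ge1$. If $K:=\#_iK_m(T_i)$ has a spanning surface of genus $g$ in the punctured manifold $Y$, then*

$$g+\tfrac12b_2(Y)>m\sum_ia(T_i)+\varepsilon mn.$$

**Proof.** Each $T_i$ contributes $m$ *sheets*, one for each number of a lane. A sheet is a copy of the tile, whose loops are the cores with that number. Let $X$ be the set of the $q:=mn$ sheets. Let $N\le2\ell q$ be the total number of their loops, and $v$ their total mass. There are at most $6\ell q$ infection circles.

Suppose that the inequality fails, so that $e/2\le N-v+\varepsilon q$. We will construct an action of $\Gamma$ on $X$ which contradicts (b).

*The characters.* The Seifert form gives $H_1(\Sigma)=(\mathbb Z/3)^{2N}$. A basis is formed by the meridians of the lanes and of the plumbed bands, lifted to one copy of the complement of the Seifert surface. Lift all infection circles to this copy.

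Lemma 2 gives a space $P$ with $\dim P\ge v-\varepsilon q$, on which $|\sigma(K,\chi)|\le4e\le24\ell q$. Every circle $\eta$ defines a linear form $\varphi_\eta(\chi):=\chi(\tilde\eta)$ on $P$. All circles around the single lane of a loop $\alpha$ define the same form $x_\alpha$. A pair circle defines the sum of the forms of its two loops. Put

$$\Psi:=\sum_\eta\mathrm{sign}(\eta)\,Q^{\mathrm{kind}(\eta)}[\varphi_\eta\ne0].$$

The signature of a trefoil at $\omega$ is $\pm2$. So (ii) and (iii) give $4M|\Psi|\le24\ell q+CN$ on $P$, and hence $|\Psi|\le(6+C)\ell q/M$.

*Balanced classes.* Group the circles with non-zero form into *classes*, according to their form up to sign. The weight of a class is the sum of the numbers $\mathrm{sign}(\eta)Q^{\mathrm{kind}(\eta)}$ over its circles.

Apply Lemma 3 with $\Omega=6\ell qQ^p$. By the choice of $M$, the forms of the classes of non-zero weight span a space of dimension at most $\varepsilon q$. By the choice of $Q$, at most $\varepsilon q$ classes contain $Q$ or more circles. Let $U\subset P^*$ be spanned by the forms of the classes of these two sorts. Then $\dim U\le2\varepsilon q$.

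A class whose form is not in $U$ has weight zero and fewer than $Q$ circles. It is therefore *balanced*: it has equally many positive and negative circles of each kind. In each such class fix a matching between positive and negative circles of the same kind. The meridians of the plumbed bands are all positive, so their forms lie in $U$. Hence the forms $x_\alpha$ span $P^*/U$.

*Chains.* Let $x_\alpha\notin U$, and consider the loops with form $\pm x_\alpha$. By balance, they contain equally many departures and arrivals of each slot with each label. So they form a disjoint union of chains, and their mass is a positive integer.

Choose among the $x_\alpha$ a basis of $P^*/U$. This gives at least $v-3\varepsilon q$ disjoint sets of loops, of total mass at most $v$. At most $3\varepsilon q$ of them have mass greater than $1$. So at least $v-6\varepsilon q$ of them are single chains. Call these chains *chosen*. Their forms are independent modulo $U$.

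The loops outside the chosen chains have total mass at most $6\varepsilon q$. Each has mass at least $1/(2\ell)$, so there are at most $12\ell\varepsilon q$ of them.

Call a sheet *sound* if all its loops lie in chosen chains. The pair circles of a sound sheet have forms outside $U$, so they are matched. Call a sound sheet *regular* if the partners of all its pair circles lie in sound sheets. A sheet has at most $2\ell$ pair circles. So the number of sheets which are not regular is at most

$$12\ell\varepsilon q(1+2\ell)\le36\ell^2\varepsilon q.$$

*The action.* A chosen chain of the guide $s$ has its initial loop in a sheet $x$ and its terminal loop in a sheet $y$. Put $xs:=y$. This is a partial injection of $X$, and we extend it to a permutation. Thus $\Gamma$ acts on $X$.

Let $x$ be regular, and let $o$ be a slot of a word of $W$, with letter $s^{\pm1}$. Let $\mathcal C$ be the chosen chain containing the departure of $o$ in $x$. We claim that the arrival of $o$ in $\mathcal C$ lies in the sheet $xs^{\pm1}$.

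The pair circle at the departure surrounds a loop of $\mathcal C$ and a loop of a chosen chain $\mathcal G$ of the guide $s$. Its partner sits at the arrival of $o$ in a sound sheet $y$, and has the same form up to sign. The forms of the chosen chains are independent, so the partner also surrounds loops of $\mathcal C$ and of $\mathcal G$. One of the two circles lies in an out-box and the other in an in-box. Hence $x$ and $y$ carry the two loops of $\mathcal G$, and $y=xs^{\pm1}$, as claimed.

Now let $x$ be a sheet such that $xu$ is regular for every proper prefix $u$ of a word of $W$, including the empty prefix. Let $A$ and $\kappa$ belong to its tile. For $w\in W$, consider the chosen chain through the departure of $(w,1)$ in $x$. By the claim, its arrival of $(w,|w|)$ lies in $xw$.

- If $w\in A$, these two ends form one closing loop, so $xw=x$.
- If $w\notin A$, the terminal loop in $xw$ has label $\kappa$. So the colour of $xw$ differs from $\kappa$, and $xw\ne x$.

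Therefore $x$ passes. There are at most $\ell$ prefixes, so at most $36\ell^3\varepsilon q<\lambda q$ points fail. This contradicts (b). ∎

## §6. The stable invariants are not computable

**Proof of the main theorem.** Let $\iota=\gamma_c$, or let $\iota=\mathrm{sn}$ and put $c=1$. An approximation with error at most $1$, diminished by $1$, would be an effective lower bound with error at most $2$. So suppose that $\beta$ is an effective lower bound and that $\iota^\infty-\beta\le E$ on algebraically slice knots, for some integer $E$.

Given a Turing machine, compute its test, the number $\varepsilon$, and the number $t$ of tiles. Choose integers

$$m\ge20c\ell/\varepsilon,\qquad d>\max(8\ell t/\varepsilon,\,E).$$

List the finitely many knots

$$K=\#_T\,n_TK_m(T),\qquad n_T\ge0,\qquad d\le\sum_Tn_T\le d+t.$$

For each entry of the list put $A(K):=m\sum_Tn_Ta(T)$.

Suppose that the machine does not halt. Theorem 3, applied to the multiples of $K$, gives for every knot of the list

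$$\iota^\infty(K)\ge A(K)+\varepsilon md.$$

Suppose that the machine halts. Theorems 1 and 2 give a finite set $X$ and a knot $K_X=\#_xK_m(T_x)$ with

$$\iota(K_X)\le m\sum_xa(T_x)+5c\ell|X|.$$

Let $p_T$ be the proportion of points with $T_x=T$, and take $n_T:=\lceil dp_T\rceil$. The corresponding knot $K$ is on the list. Its multiple $|X|K$ is the sum of $d$ copies of $K_X$ and of fewer than $|X|$ copies of each $K_m(T)$. Using (1), we get

$$\iota^\infty(K)\le A(K)+5c\ell d+2\ell mt\le A(K)+\varepsilon md/2.$$

We have $\varepsilon md/2>E$. So the machine runs forever if and only if

$$\beta(K)>A(K)+\varepsilon md/2$$

for every knot of the list. If these finitely many inequalities hold, the algorithm for $\beta$ confirms them in finite time. The machines which do not halt would then be recursively enumerable, which is false. ∎

**Remark 1.** A crossing change can be realised by a null-homologous annulus in a blown-up cylinder. So the gordian number of $K$ bounds from above the least number $b(K)$ of summands $\pm\mathbb{CP}^2$ needed for a spanning disk. We have $b\le2\,\mathrm{sn}+1$, because
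$$(S^2\times S^2)\#\mathbb{CP}^2\cong2\,\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2.$$
Theorem 3 applies to these manifolds. Hence the main theorem holds for $b$ as well.

**Remark 2.** In the surface of genus $(m+1)a$, stabilisations serve only to cap off the link $\Phi$. Their number is independent of $m$, which is why any finite price can be absorbed. The method gives no control of $\Phi$ in the 4-ball itself, and so it does not treat the stable value of $g_4$.

**Remark 3.** The theorem does not decide whether the integers $\mathrm{sn}(K)$ and $\gamma_c(K)$ are computable. If one of them is, then the convergence of $\iota(nK)/n$ admits no rate computable from a diagram of $K$.
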